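\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
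\newcommand{\TV}{\mathrm{TV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Total variation mixing for stochastic 2D Navier--Stokes equations]{Strong Feller property and mixing in total variation for the 2D Navier--Stokes equations with a degenerate multiplicative Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H15, 60H07, 37A25}
\keywords{Stochastic Navier--Stokes equations, strong Feller property, total variation, hypoellipticity}

\begin{abstract}
We prove that the 2D Navier--Stokes equations on the torus, driven by a white-in-time noise in as few as four Fourier directions, mix exponentially fast in total variation. The noise coefficients may depend on the solution. It suffices that they be Lipschitz on bounded sets, nonzero at the origin, and of linear growth below an explicit threshold. If they vanish nowhere, the semigroup is strong Feller. To our knowledge, both conclusions are new even for additive noise: the theorems of Hairer and Mattingly, and of Dong and Peng, give the asymptotic strong Feller property and mixing for differentiable observables. The main step is a Norris-type lemma whose loss for long brackets is small enough to be absorbed by the viscous dissipation.
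\end{abstract}

\maketitle

\section{Introduction and main results}

Statistical theories of turbulence describe a fluid which is stirred at a few large scales and forgets its initial state. The stirring may react to the flow, so it is natural to model it by a finite-dimensional noise whose intensity depends on the solution. A basic question is in what sense the initial state is forgotten. Since the noise has finitely many components and the fluid has infinitely many, the laws of two solutions could conceivably approach each other weakly while staying mutually singular forever. We show that this does not happen.

Let us recall what is known for the 2D Navier--Stokes equations. When all modes are suitably forced, Flandoli and Maslowski \cite{FM95} proved the strong Feller property, and Goldys and Maslowski \cite{GM05} obtained exponential mixing in total variation. For a related equation, Eckmann and Hairer \cite{EH01} allowed finitely many unforced modes. For an additive noise in only a few modes, Hairer and Mattingly \cite{HM06,HM08,HM11}, building on \cite{EM01,MP06}, introduced the asymptotic strong Feller property as a substitute, and proved unique ergodicity and a spectral gap in Wasserstein distances. Kuksin, Nersesyan and Shirikyan \cite{KNS20} treated bounded degenerate noises, and Peng, Zhai and Zhang \cite{PZZ24} treated pure jump noises. Recent criteria based on weak observability or on the range of the Malliavin derivative \cite{LX26b,LXZ26,LLS26} also lead to asymptotic smoothing or to mixing in weak metrics. To our knowledge, it has remained open whether the model of \cite{HM06} is strong Feller, and whether it mixes in total variation.

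For multiplicative noise in sufficiently many directions, Odasso \cite{Od08} proved exponential mixing, and Ferrario and Zanella \cite{FZ23} proved asymptotic stability for coefficients of up to linear growth. The work closest to ours is that of Dong and Peng \cite{DP24}. They allow four directions, and assume that the coefficients are bounded, nowhere zero, and twice differentiable with bounded derivatives. They prove exponential mixing for $C^1$ observables. We obtain exponential mixing for measurable observables, and we weaken each of these three assumptions.

We work with the vorticity, in the space $H$ of real square integrable functions with zero mean on $\T^2=[-\pi,\pi]^2$. Its scalar product and norm are $\la\cdot,\cdot\ra$ and $\|\cdot\|$. Let $\{e_k\}$, $k\in\Z^2_*=\Z^2\setminus\{0\}$, be the usual orthonormal basis, in which $e_k$ and $e_{-k}$ are multiples of $\sin(k\cdot x)$ and $\cos(k\cdot x)$. Fix a finite nonempty set $\cZ_0=-\cZ_0\subset\Z^2_*$. Put $d=|\cZ_0|$ and identify $E=\operatorname{span}\{e_k:k\in\cZ_0\}$ with $\R^d$. The equation is
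\begin{equation}\label{NS}
\dd w_t=\big(\nu\Delta w_t+B(w_t,w_t)\big)\dd t+Q(w_t)\,\dd W_t,\qquad B(u,v)=-(\cK u\cdot\nabla)v .
\end{equation}
Here $\nu>0$, $\cK$ is the Biot--Savart operator, $W$ is a standard Brownian motion in $E$ on a filtered space $(\Omega,\cF,(\cF_t),\PP)$ satisfying the usual conditions, and $Q(w)$ is a $d\times d$ matrix. We write $|Q|$ for the Hilbert--Schmidt norm. The noise of \cite{DP24} is the diagonal case $Q(w)\dd W=\sum_{k\in\cZ_0}q_k(w)e_k\,\dd W_k$.

\begin{condition}\label{C1}
The set $\cZ_0$ generates the group $\Z^2$ and contains two nonparallel vectors of different lengths.
\end{condition}

This is the condition of \cite{HM06,DP24}. It holds for $\cZ_0=\{\pm(1,0),\pm(1,1)\}$.

\begin{condition}\label{C2}\leavevmode
\begin{itemize}
\item[(i)] $Q$ is Lipschitz on bounded subsets of $H$.
\item[(ii)] $\limsup_{\|w\|\to\infty}|Q(w)|^2/\|w\|^2<2\nu$.
\item[(iii)] Either {\rm(a)} $Q=\operatorname{diag}(q_k)$ and $q_k(0)\ne0$ for all $k\in\cZ_0$, or {\rm(b)} $Q(w)$ is invertible for every $w\in H$.
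\end{itemize}
\end{condition}

\begin{remark}
If $Q$ satisfies (i) and grows at most linearly, then \eqref{NS} has a unique solution in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);H^1)$. It is a Markov process, it is unique in law, and it depends continuously in probability on $w_0$, locally uniformly in time. These facts are standard: see \cite{LiR10} for Lipschitz $Q$, and use truncation and the energy estimate in general.
\end{remark}

Let $P_t(v,\cdot)$ be the law of $w_t$ when $w_0=v$, let $P_tf(v)=\int f\,\dd P_t(v,\cdot)$, and put $\|\mu-\mu'\|_{\TV}=\sup_A|\mu(A)-\mu'(A)|$. Our main result is the following.

\begin{theorem}\label{main}
Assume Conditions \ref{C1} and \ref{C2}.
\begin{itemize}
\item[(i)] Equation \eqref{NS} has a unique invariant probability measure $\mu_*$. Let $V(v)=1+\|v\|^2$. There are $C,\gamma>0$ such that, for every Borel function $f$ with $|f|\le V$,
\begin{equation}\label{mix}
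\Big|P_tf(v)-\int_Hf\,\dd\mu_*\Big|\le Ce^{-\gamma t}V(v),\qquad v\in H,\ t\ge0.
\end{equation}
In particular, $\|P_t(v,\cdot)-\mu_*\|_{\TV}\le Ce^{-\gamma t}(1+\|v\|^2)$.
\item[(ii)] If $\bar q=\sup|Q|<\infty$ and $0<\eta<\nu/\bar q^{\,2}$, then \eqref{mix} also holds for $V(v)=e^{\eta\|v\|^2}$, with constants depending on $\eta$.
\item[(iii)] For every $t>0$, the map $v\mapsto P_t(v,\cdot)$ is continuous in total variation at each point where $Q(v)$ is invertible. In particular, if $Q$ is invertible everywhere, then $P_t$ is strong Feller.
\end{itemize}
\end{theorem}

\begin{proof}
Part (iii) is proved in Section \ref{S43}. For (i) and (ii) we check the two hypotheses of Harris' theorem, which is recalled in Lemma \ref{harris}.

By It\^o's formula, $\|w_t\|^2$ has drift $-2\nu\|\nabla w_t\|^2+|Q(w_t)|^2$. In case (ii), the drift of $V(w_t)$ is at most $\eta V(w_t)\big(\bar q^{\,2}-2(\nu-\eta\bar q^{\,2})\|w_t\|^2\big)$. So for both choices of $V$ the drift is at most $-cV+C$. Localisation and Fatou's lemma give $P_tV\le e^{-ct}V+C_V$.

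Proposition \ref{TV} below and the irreducibility result of Proposition \ref{irr} provide a set $\mathcal U$, a small ball about $0$ in a space of analytic functions, with two properties. First, $\|P_1(u,\cdot)-P_1(u',\cdot)\|_{\TV}\le1/2$ for $u,u'\in\mathcal U$. Second, for each $R$ there are $T,p>0$ with $P_T(v,\mathcal U)\ge p$ for $\|v\|\le R$. Running two solutions independently up to time $T$, we get
\[
\|P_{T+1}(v,\cdot)-P_{T+1}(\tilde v,\cdot)\|_{\TV}\le1-p^2/2,\qquad\|v\|,\|\tilde v\|\le R.
\]
Thus Lemma \ref{harris} applies.
\end{proof}

For $r\in(0,1]$ and $R>0$ put
\[
\|v\|_{(r)}=\big\|e^{r\sqrt{-\Delta}}v\big\|,\qquad
\cB_{r,R}=\big\{v\in H:\ \|v\|_{(r)}\le R,\ Q(v)\text{ is invertible},\ |Q(v)^{-1}|\le R\big\}.
\]

\begin{proposition}[Total variation estimate]\label{TV}
Assume Conditions \ref{C1} and \ref{C2}{\rm(i),(ii)}. For $r\in(0,1]$ and $R\ge1$ there are $C,\eps_0>0$ such that
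\[
\|P_t(v,\cdot)-P_t(\tilde v,\cdot)\|_{\TV}\le C|\log\eps|^{-1/6}
\]
whenever $0<\eps\le\eps_0$, $v,\tilde v\in\cB_{r,R}$, $\|v-\tilde v\|\le\eps$ and $t\ge C|\log\eps|^{-1/6}$.
\end{proposition}

\begin{example}
All three parts of Theorem \ref{main} apply to the additive noise of \cite{HM06} and to every noise covered by \cite{DP24}. Part (ii) contains the main theorem of \cite{DP24}.
\end{example}

\begin{example}
Condition \ref{C2} holds for $q_k(w)=a_k+b_k\la w,e_k\ra$ with $a_k\ne0$ and $b_k^2<2\nu$. For $b_k\neq0$ these coefficients are unbounded and have zeros. It also holds for $q_k(w)=f_k(\|w\|)$ with $f_k$ bounded, Lipschitz and $f_k(0)\ne0$. Thus the noise may be switched off outside an arbitrarily small ball.
\end{example}

Some nondegeneracy at the origin is needed. If $Q$ vanishes near $0$, then $\delta_0$ is invariant, while $ce^{-\nu t}e_{(1,0)}$ is a solution for small $c\neq0$. Moreover, Condition \ref{C1} is necessary, and the constant $2\nu$ is optimal in the class (b).

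\begin{proposition}\label{sharp}\leavevmode
\begin{itemize}
\item[(i)] Suppose that Condition \ref{C1} fails and $Q$ satisfies Condition \ref{C2}. Then there are arbitrarily small $v$ such that $P_t(v,\cdot)$ and $P_t(0,\cdot)$ are mutually singular for all $t$.
\item[(ii)] There are a set $\cZ_0$ satisfying Condition \ref{C1} and an everywhere invertible $Q$, Lipschitz on bounded sets and with $|Q(w)|^2\le6+2\nu\|w\|^2$, for which \eqref{NS} has no invariant probability measure.
\end{itemize}
\end{proposition}

We now explain the proof of Proposition \ref{TV}. The link between null controllability and the strong Feller property is classical for linear equations; see \cite{DZ96} and, recently, \cite{LX26a}. We follow the strategy of Lebeau and Robbiano \cite{LR95}. In time $\tau$, viscosity damps frequencies above $N$ by $e^{-\nu N^2\tau}$. If the lower frequencies can be controlled at cost $\exp(N^{2-c})$, then infinitely many corrections fit into a finite time, and two solutions can be made to meet exactly.

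A mode of frequency $N$ is reached by a bracket of length $n=O(N)$. The usual Norris lemma \cite{No86} loses a fixed power at each bracket, which leads to a cost doubly exponential in $n$, and the argument of \cite{DP24} is qualitative. We obtain the cost $\exp(Cn^{3/2}\log n)$. The idea is to remove about $\sqrt n$ letters from a bracket at once. For this we combine a stochastic Taylor expansion, as in Kusuoka and Stroock \cite{KS85}, with the Carbery--Wright inequality \cite{CW01}, whose use on Wiener chaos we take from \cite{NP13}.

To turn a control into a coupling, we regard the solution as a function of the path $\zeta=\int Q(w)\dd W$, so that $Q$ is never differentiated. A deterministic shift of $\zeta$ is realised by a strong feedback and Girsanov's theorem, in the manner of \cite{HMS11,KuS20}. The shift we need is not adapted. We select it at random from a finite set, using the exponential weights of McSherry and Talwar \cite{MT07}. The resulting modulus of continuity is logarithmic; we do not prove a gradient bound for $P_tf$.

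The paper is organised as follows. Section \ref{S2} contains estimates on the solutions and on the brackets. Section \ref{S3} gives the quantitative invertibility of the Malliavin matrix. Proposition \ref{TV} and the strong Feller property are proved in Section \ref{S4}, and irreducibility in Section \ref{S5}. Harris' theorem and Proposition \ref{sharp} are treated in the Appendix.

\section{Preliminaries}\label{S2}

\subsection{Notation}
We relabel the basis of $E$ as $e_1,\dots,e_d$ and set $M_0=\max_{k\in\cZ_0}|k|$. Let $H_N=\operatorname{span}\{e_k:|k|\le N\}$. The orthogonal projections onto $H_N$ and $E$ are $\Pi_N$ and $\Pi_E$, and $\Pi_\infty$ is the identity. We put $\|v\|_\alpha=\|(-\Delta)^{\alpha/2}v\|$ and $\tilde B(u,v)=B(u,v)+B(v,u)$. The supremum norm of a path is $\|\cdot\|_\infty$. Constants $C,c>0$ may change from line to line and depend on $\nu,\cZ_0,Q$. Once $r$ and $R$ are fixed, they may depend on these too.

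We use the standard relations
\begin{equation}\label{B}
\begin{gathered}
\la B(u,v),v\ra=0,\qquad|\la B(v,u),v\ra|\le C\|u\|\|v\|^{1/2}\|v\|_1^{3/2},\\
\|B(u,v)\|\le C\|u\|_1\|v\|_1,\qquad
\big\|e^{r\sqrt{-\Delta}}B(u,v)\big\|_{-3/2}\le C\|u\|_{(r)}\|v\|_{(r)}\quad(r\ge0).
\end{gathered}
\end{equation}
The last constant does not depend on $r$. Indeed, for $r=0$ the bound follows from $B(u,v)=-\operatorname{div}(v\,\cK u)$, $H^1\subset L^4$ and $L^{4/3}\subset H^{-1/2}$. For $r>0$, use $e^{r|k|}\le e^{r|j|}e^{r|k-j|}$ and apply the same product estimate to the weighted moduli of the Fourier coefficients.

\subsection{A priori estimates on the solutions}
Let $\zeta$ be a continuous path in $E$ with $\zeta_0=0$, and let $M\in[M_0,\infty]$. We denote by $\Phi^M_t(v,\zeta)$ the mild solution of
\begin{equation}\label{gal}
\dd z=\big(\nu\Delta z+\Pi_MB(z,z)\big)\dd t+\dd\zeta,\qquad z_0=\Pi_Mv,
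\end{equation}
and write $\Phi=\Phi^\infty$. It depends only on $\zeta|_{[0,t]}$. The next lemma is a form of the Gevrey estimates of Foias and Temam \cite{FT89}.

\begin{lemma}\label{det}
For $R\ge1$ there are $T_R\in(0,1]$ and $C_R$ such that the following holds for $\|v\|\le R$, $\|\zeta\|_\infty\le2$, $t\le T_R$ and all $M\in[M_0,\infty]$.
\begin{itemize}
\item[(i)] $\Phi^M_t(v,\zeta)$ and its first two derivatives in $(v,\zeta)$ are bounded by $C_R$.
\item[(ii)] $\|\Phi_t(v,\zeta)\|_{(t)}\le C(\|v\|+\|\zeta\|_\infty)$, with $C$ independent of $R$.
\item[(iii)] If $r\in(0,1]$ and $\|v\|_{(r)}\le R$, then
\[
\|\Phi_t(v,\zeta)\|_{(r)}\le\|v\|_{(r)}+C_R(t^{1/4}+\|\zeta\|_\infty),\qquad
\|\Phi_t(v,\zeta)-\Phi_t^M(v,\zeta)\|\le C_Re^{-rM}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The mild equation is $z=\Pi_M(a+\mathcal D(z,z))$, where
\[
a_t=e^{\nu t\Delta}v+\zeta_t+\int_0^t\nu\Delta e^{\nu(t-s)\Delta}\zeta_s\,\dd s,\qquad
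\mathcal D(y,z)_t=\int_0^te^{\nu(t-s)\Delta}B(y_s,z_s)\,\dd s .
\]
For $t\le1$, the operators $e^{\nu t\Delta}$ and $e^{t\sqrt{-\Delta}+\nu t\Delta}$ are uniformly bounded on $H$, and have norm at most $Ct^{-3/4}$ from $H^{-3/2}$ to $H$. By \eqref{B}, $\mathcal D$ has norm at most $CT^{1/4}$ for each of the norms
\[
\sup_{t\le T}\|z_t\|,\qquad\sup_{t\le T}\|z_t\|_{(t)},\qquad\sup_{t\le T}\|z_t\|_{(r)}.
\]
So for small $T=T_R$, Picard iteration converges in each of these norms to a solution whose norm is at most twice that of $a$. (For the third norm we assume $\|v\|_{(r)}\le R$.) This gives (ii) and the first bound in (iii).

In the first norm, the iteration converges uniformly for complex data with $\|v\|\le R+1$ and $\|\zeta\|_\infty\le3$. The limit is bounded and holomorphic, and Cauchy's estimates give (i). Finally,
\[
\Phi-\Phi^M=(1-\Pi_M)\Phi+\Pi_M\big(\mathcal D(\Phi,\Phi)-\mathcal D(\Phi^M,\Phi^M)\big).
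\]
In the first norm, the first term is at most $C_Re^{-rM}$, and the second is at most half of the left side if $T_R$ is small.
\end{proof}

From now on, for the solution $w$ of \eqref{NS} with $w_0=v$, we set
\[
\zeta_t=\int_0^tQ(w_s)\,\dd W_s .
\]
Then $w_t=\Phi_t(v,\zeta)$ as long as Lemma \ref{det} applies. Let $[\zeta]_t$ be the $\frac13$-H\"older seminorm of $\zeta$ on $[0,t]$. It is continuous in $t$, since $\zeta$ is locally $\frac25$-H\"older. Given $\tau>0$, define the stopping time
\begin{equation}\label{theta}
\theta=\tau\wedge\inf\{t:[\zeta]_t\ge1\}.
\end{equation}

\begin{lemma}\label{stop}
Fix $r\in(0,1]$ and $R\ge1$. If $\tau$ is small enough, $R'\le R$ and $v\in\cB_{r,R'}$, then $\PP(\theta<\tau)\le C\tau$, and for $s,t\le\theta$,
\[
|\zeta_t|\le\tau^{1/3},\quad w_t\in\cB_{r,R'+C\tau^{1/4}},\quad\|w_t-w_s\|\le C|t-s|^{1/3},\quad|Q(w_t)-Q(w_s)|\le|t-s|^{1/4}.
\]
\end{lemma}

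\begin{proof}
The bound on $\zeta$ is immediate, and Lemma \ref{det}(iii) bounds $\|w_t\|_{(r)}$. Hence the drift in \eqref{NS} is bounded in $H$ up to time $\theta$, which gives the bound on $w_t-w_s$. Since $Q$ is Lipschitz on bounded sets and $\tau$ is small, the bounds on $Q(w_t)-Q(w_s)$ and on $Q(w_t)^{-1}$ follow. The martingale $\zeta_{\cdot\wedge\theta}$ has a bounded diffusion coefficient. The Burkholder--Davis--Gundy inequality, Kolmogorov's criterion and scaling therefore give $\E[\zeta]_\theta^{12}\le C\tau^2$. On $\{\theta<\tau\}$ we have $[\zeta]_\theta=1$.
\end{proof}

\subsection{The length of the brackets}
Let $\cV_0=\{e_1,\dots,e_d\}$ and
\[
\cV_l=\{\tilde B(e_j,\chi):1\le j\le d,\ \chi\in\cV_{l-1}\}\subset H_{(l+1)M_0}.
\]

\begin{lemma}\label{brackets}
Under Condition \ref{C1} there is $C_0\ge1$ such that, for all $N\ge1$ and $p\in H$,
\[
\|\Pi_Np\|\le C_0^N\max\{|\la p,\chi\ra|:\chi\in\cV_l,\ l\le C_0N\}.
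\]
\end{lemma}

\begin{proof}
For $\varphi_k=e^{ik\cdot x}$ we have, up to a sign,
\begin{equation}\label{triad}
\tilde B(\varphi_j,\varphi_k)=(j^\perp\cdot k)\big(|j|^{-2}-|k|^{-2}\big)\varphi_{j+k}.
\end{equation}
Call the step $k\to k+j$ admissible if $j\in\cZ_0$, $j^\perp\cdot k\ne0$ and $|j|\ne|k|$. The coefficient in \eqref{triad} then has modulus at least $(M_0^2+1)^{-2}$. By \cite[Proposition 4.4]{HM06}, under Condition \ref{C1} every $k\in\Z^2_*$ can be reached from $\cZ_0$ by admissible steps. We claim that $C|k|$ steps suffice.

Fix nonparallel $a,b\in\cZ_0$. For $k=\alpha a+\beta b$ with real $\alpha,\beta$, put $|k|_*=|\alpha|+|\beta|$. Let $|k|_*$ be large. After changing signs and exchanging $a$ and $b$, we may assume $\alpha\ge\beta\ge0$. If $\beta\neq0$, the step $k-a\to k$ is admissible. If $\beta=0$, so are the steps
\[
k-2a+b\to k-a+b\to k+b\to k .
\]
In both cases the starting point $k'$ satisfies $|k'|_*=|k|_*-1$. Thus $k$ is reached in at most $3|k|_*$ steps from a fixed finite subset of $\Z^2_*$, which proves the claim.

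Each $\varphi_j$ with $j\in\cZ_0$ is a complex linear combination of $e_1,\dots,e_d$. Hence $\varphi_k$ is a combination of elements of some $\cV_l$, $l\le C|k|$, with coefficients of total modulus at most $C^{|k|}$. Summing over $|k|\le N$ gives the lemma.
\end{proof}

\section{Quantitative invertibility of the Malliavin matrix}\label{S3}

Fix $r\in(0,1]$ and $R\ge1$. For a large parameter $L$ set
\begin{equation}\label{par}
\tau=L^{-1/6},\qquad M=L^2 .
\end{equation}
Let $v\in\cB_{r,R}$, let $\theta$ be as in \eqref{theta}, and put $z_t=\Phi^M_t(v,\zeta)$ for $t\le\theta$. Thus $z$ solves the Galerkin system driven by the forcing path of the true solution. The adjoint of its linearisation is the ordinary differential equation
\begin{equation}\label{adj}
\dot p_t=-A_t^*p_t\quad\text{in }H_M,\qquad A_t=\nu\Delta+\Pi_M\tilde B(z_t,\cdot).
\end{equation}
As a function of $p_\tau$, the integral $\int_0^\tau|\Pi_Ep_t|^2\dd t$ is the quadratic form of the Malliavin matrix of $z_\tau$ with respect to $\zeta$. The goal of this section is the following bound. Constants do not depend on $L$ or $v$.

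\begin{proposition}\label{obs}
If $L$ is large enough, there is an event $\Omega_1\subset\{\theta=\tau\}$ with $\PP(\Omega_1)\ge1-C\tau$ on which every solution of \eqref{adj} satisfies
\begin{equation}\label{obsineq}
\|p_0\|\le\exp(L^{19/20})\,\|\Pi_Ep\|_{L^2(0,\tau)}+e^{-L}\|p_\tau\| .
\end{equation}
\end{proposition}

We first prove an abstract Norris-type lemma, for which we need some notation and two auxiliary lemmas. Consider words $I$ in the letters $0,1,\dots,d$, including the empty word $\varnothing$. The letter $0$ has weight $2$, the other letters have weight $1$, and $|I|$ is the total weight. There are at most $C^k$ words of weight at most $k$.

Let $\sigma_t$ be a continuous adapted $d\times d$ matrix process with $|\sigma_t|,|\sigma_t^{-1}|\le\kappa$, and let $a=\sigma\sigma^*$. A family $(g_I)_{|I|\le k+2}$ of progressively measurable real processes is a \emph{chain of depth $k$} if
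\begin{equation}\label{chain}
\dd g_I=\sum_{j=1}^dg_{jI}\,(\sigma\,\dd W)^j+\Big(g_{0I}+\frac12\sum_{i,j=1}^da^{ij}g_{ijI}\Big)\dd t,\qquad|I|\le k.
\end{equation}
In the next three lemmas, $C$ and a large constant $\Lambda_0$ depend only on $d$ and $\kappa$. In them, probabilities and the norms $\|\cdot\|_{L^q}$ are conditional on $\cF_0$, so initial values are treated as constants.

Put $W^0_t=t$ and $\cI_\varnothing=1$. For $J=j_1\cdots j_k$ define the iterated It\^o integral
\[
\cI_J(t)=\int_{0<t_1<\dots<t_k<t}\dd W^{j_1}_{t_1}\cdots\dd W_{t_k}^{j_k}.
\]

\begin{lemma}\label{gram}
For $l\ge0$ and real numbers $c_J$, we have $\big\|\sum_{|J|=l}c_J\cI_J(1)\big\|_{L^2}^2\ge\frac1{l!}\sum_{|J|=l}c_J^2$.
\end{lemma}

\begin{proof}
Write $J=0^{b_0}j_10^{b_1}\cdots j_k0^{b_k}$ with $j_i\ne0$, and $c_J=c_{j,b}$. Then $\cI_J(t)$ is the iterated integral, with respect to $W^{j_1},\dots,W^{j_k}$, of $\prod_{i=0}^ku_i^{b_i}/b_i!$, where $u_0,\dots,u_k$ are the gaps between $0,t_1,\dots,t_k,t$. Different strings $j=(j_1,\dots,j_k)$ give orthogonal variables. Let $S(t)=\sum_{|J|=l}c_J\cI_J(t)$. By scaling and It\^o's isometry,
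\[
l!\,\|S(1)\|_{L^2}^2=\int_0^\infty e^{-t}\|S(t)\|_{L^2}^2\dd t
=\sum_{k,j}\int_{\R_+^{k+1}}\Big(\sum_bc_{j,b}\prod_i\frac{u_i^{b_i}}{b_i!}\Big)^2e^{-\sum_iu_i}\dd u .
\]
The polynomial in parentheses is homogeneous, of degree $(l-k)/2$. The Laguerre polynomials are orthonormal for $e^{-u}\dd u$ and have leading terms $(-u)^b/b!$. So the coefficient of this polynomial on the product of the Laguerre polynomials of degrees $b_0,\dots,b_k$ is $\pm c_{j,b}$. Bessel's inequality finishes the proof.
\end{proof}

We shall use the Carbery--Wright inequality \cite[Theorem 8]{CW01}. It says that a nonzero polynomial $S$ of degree at most $D$ in independent standard Gaussian variables satisfies
\begin{equation}\label{CW}
\PP\big(|S|<\lambda\|S\|_{L^2}\big)\le CD\lambda^{1/D},\qquad\lambda>0,
\end{equation}
with an absolute constant $C$. By approximation in $L^2$, it holds for every nonzero $S$ in the sum of the Wiener chaoses of order at most $D$.

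\begin{lemma}\label{block}
Let $m\ge4$ be an integer, $\Lambda\ge\max\{m,\Lambda_0\}$ and $t_0=\Lambda^{-26}$. Let $(G_J)$ be a chain of depth $2m$ such that, for all $J$ and $t\le t_0$,
\[
\|G_J(t)\|_{L^2}\le2,\qquad|\sigma_t-\sigma_0|\le t_0^m,\qquad\max_{|I|\le m}|G_I(0)|\ge1 .
\]
Then there is an $\cF_0$-measurable $t_*\in[0,t_0]$, taking finitely many values, with
\[
\PP\big(|G_\varnothing(t_*)|<\Lambda^{-23m}\big)\le C\Lambda^{-3}.
\]
\end{lemma}

\begin{proof}
Let $X_0,\dots,X_d$ be noncommuting symbols, and write $X_I$ for the product corresponding to $I$. Extend $X_I\mapsto G_I$ to a linear map $G[\cdot]$. Put
\[
Y_l=\sum_{j=1}^d\sigma_0^{jl}X_j\quad(1\le l\le d),\qquad Y_0=X_0+\frac12\sum_{l=1}^dY_l^2,\qquad\hat G_J=G[Y_J].
\]
Each $Y_J$ is a combination of the $X_I$ with $|I|=|J|$, with coefficients of total modulus at most $C^{|J|}$. Since $|\sigma_0^{-1}|\le\kappa$, the same holds with $X$ and $Y$ exchanged. Hence
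\begin{equation}\label{hat}
\|\hat G_J(t)\|_{L^2}\le C^m,\qquad\max_{|J|\le m}|\hat G_J(0)|\ge C^{-m}.
\end{equation}
By \eqref{chain}, for $|J|\le2m$,
\[
\dd\hat G_J=\sum_{l=0}^d(\hat G_{lJ}+\mathfrak e_{l,J})\,\dd W^l,\qquad\|\mathfrak e_{l,J}(t)\|_{L^2}\le C^mt_0^m,
\]
where $\mathfrak e_{l,J}$ collects the terms containing $\sigma_t-\sigma_0$ or $a_t-a_0$. We substitute this identity into itself repeatedly, leaving the terms $\mathfrak e_{l,J}$ unexpanded. This gives
\[
G_\varnothing(t)=S(t)+\mathcal R(t),\qquad S=\sum_{l=0}^{2m}S_l,\qquad S_l(t)=\sum_{|J|=l}\hat G_J(0)\cI_J(t).
\]
The remainder $\mathcal R$ is a sum of at most $C^m$ iterated integrals. In each of them, either the innermost integrand is some $\mathfrak e_{l,J}$, or it is some $\hat G_J$ and the integrations have total weight $|J|>2m$. An integration of weight $i\in\{1,2\}$ multiplies $\sup_{t\le t_0}\|\cdot\|_{L^2}$ by at most $t_0^{i/2}$. Therefore
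\begin{equation}\label{rem}
\|\mathcal R(t)\|_{L^2}\le C^mt_0^m\le\Lambda^{-25m},\qquad t\le t_0.
\end{equation}

By scaling, $S(x^2t_0)$ has the law of $\sum_lx^lt_0^{l/2}S_l(1)$ for $x\in[0,1]$. This is a polynomial in $x$ of degree at most $2m$ with coefficients in $L^2$. By Lagrange interpolation at the points $i/(2m)$, $0\le i\le2m$, each coefficient has norm at most $(4e)^{2m}$ times the largest norm of a value at these points. So by Lemma \ref{gram} and \eqref{hat}, one of the times $t_*=(i/2m)^2t_0$ satisfies
\[
\|S(t_*)\|_{L^2}\ge C^{-m}m^{-m/2}t_0^{m/2}\ge\Lambda^{-14m}.
\]
Now \eqref{CW}, with $D=2m$ and $\lambda=\Lambda^{-8m}$, gives $\PP(|S(t_*)|<\Lambda^{-22m})\le Cm\Lambda^{-4}$. By \eqref{rem}, $\PP(|\mathcal R(t_*)|>\Lambda^{-23m})\le\Lambda^{-4m}$. The lemma follows.
\end{proof}

\begin{lemma}[Norris lemma for long words]\label{norris}
Let $n\ge16$ be an integer and $\Lambda\ge\max\{n,\Lambda_0\}$. Assume that $|\sigma_t-\sigma_s|\le|t-s|^{1/4}$ for all $s,t$. Let $(g_I)$ be a chain of depth $3n$ with
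\[
\max_{|I|\le3n}|g_I(0)|\le\Lambda^n,\qquad\max_{|I|>3n}\sup_t|g_I(t)|\le\Lambda^n,\qquad\max_{|I|\le n}|g_I(0)|\ge\Lambda^{-n}.
\]
Then
\[
\PP\Big(\sup_{t\le1/\Lambda}|g_\varnothing(t)|\ge\Lambda^{-Cn^{3/2}}\Big)\ge\frac12 .
\]
\end{lemma}

\begin{proof}
Let $m=\lceil\sqrt n\,\rceil$, so that $4\le m\le n/2$, and let $t_0=\Lambda^{-26}$. Put
\[
\rho_i=\Lambda^{-52m-50i},\qquad\cN_i(t)=\max_{|I|\le3n}\rho_i^{|I|}|g_I(t)| .
\]
We construct stopping times $0=s_0\le s_1\le\cdots$ by a procedure which at each stage fails, stops or continues. Let $I_i$ be the first word, in some fixed order, which attains the maximum $\cN_i(s_i)$. Whenever stage $i$ is reached we shall have
\begin{equation}\label{ind}
\cN_i(s_i)\ge\rho_i^{2n},\qquad|I_i|\le2n-im/4 .
\end{equation}
For $i=0$, both claims follow from $\cN_0(0)\ge(\rho_0/\Lambda)^n>\rho_0^{2n}\Lambda^n$.

Suppose that stage $i$ is reached, and condition on $\cF_{s_i}$. The processes
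\[
G_I(t)=\rho_i^{|I|}g_I(s_i+\rho_i^2t)/\cN_i(s_i)
\]
form a chain of depth $3n$ for the rescaled Brownian motion and the matrix $\sigma_{s_i+\rho_i^2t}$. On $[0,t_0]$ this matrix varies by at most $\rho_i^{1/2}\le t_0^m$. We have $|G_I(0)|\le1$ for $|I|\le3n$, with equality for $I=I_i$. For $|I|>3n$, \eqref{ind} gives $|G_I|\le\rho_i^n\Lambda^n\le1$.

Let $u=\max_I\sup_{t\le t_0}\|G_I(t)\|_{L^n}$. It is finite, by downward induction on $|I|$. The Burkholder--Davis--Gundy inequality in $L^n$ has constant $C\sqrt n$, so $u\le1+C(\sqrt{nt_0}+t_0)u$. Hence $u\le2$. As there are at most $C^n$ words, it follows that $\|\max_I|G_I(t)|\|_{L^n}\le C$ for each $t\le t_0$.

Write $I_i=I'I''$, where $I'$ is the longest prefix of weight at most $m$. Since $2m+|I''|\le3n$, the family $(G_{JI''})_{|J|\le2m+2}$ is a chain of depth $2m$. It satisfies the hypotheses of Lemma \ref{block}. With $t_*$ from that lemma, and by Markov's inequality,
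\begin{equation}\label{succ}
|G_{I''}(t_*)|\ge\Lambda^{-23m},\qquad\max_I|G_I(t_*)|\le\Lambda
\end{equation}
hold with probability at least $1-\Lambda^{-2}$. Set $s_{i+1}=s_i+\rho_i^2t_*$. The procedure fails if \eqref{succ} is false. It stops if \eqref{succ} holds and $I''=\varnothing$.

In the remaining case it continues, and $|I''|\le|I_i|-m+1$. For every $I$,
\[
\rho_{i+1}^{|I|}|g_I(s_{i+1})|=\Lambda^{-50|I|}|G_I(t_*)|\,\cN_i(s_i).
\]
For $I=I''$ this is at least
\[
\Lambda^{-50|I''|-23m}\cN_i(s_i)\ge\Lambda^{-100n}\cN_i(s_i)\ge\rho_{i+1}^{2n}.
\]
For $|I|\ge|I''|+m/2$ it is at most $\Lambda^{-50|I''|-25m+1}\cN_i(s_i)$, which is strictly less than its value at $I''$. Therefore $|I_{i+1}|<|I''|+m/2\le|I_i|-m/4$. This proves \eqref{ind} for $i+1$.

By \eqref{ind}, only stages $i\le8n/m\le8\sqrt n$ can be reached. So the procedure fails with probability at most $(8\sqrt n+1)\Lambda^{-2}\le1/2$. Otherwise it stops at some stage $i\le8\sqrt n$. Then $s_{i+1}\le\sum_j\rho_j^2\le1/\Lambda$, and
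\[
|g_\varnothing(s_{i+1})|\ge\Lambda^{-23m}\rho_i^{2n}\ge\Lambda^{-Cn^{3/2}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{obs}]
Set
\[
N=L^{3/5},\qquad n=\lceil3C_0N\rceil,\qquad\Lambda=L^{20},\qquad\sigma_t=Q(w_{t\wedge\theta}).
\]
By Lemma \ref{stop}, $\sigma$ satisfies the assumptions of Lemma \ref{norris}, with $\kappa$ independent of $L$. Let $\delta=\Lambda^{-Cn^{3/2}}$ be the threshold in that lemma, so that
\begin{equation}\label{delta}
\delta\ge\exp(-CL^{9/10}\log L).
\end{equation}
For $t\le\theta$ we have $\|z_t\|\le C_R$, and so $\|A_t\|\le CL^4$ by \eqref{B}. Hence every solution of \eqref{adj} satisfies
\begin{equation}\label{slow}
\|p_t-p_s\|\le CL^{-1}\|p_s\|\qquad\text{if }s,t\le\theta,\ |t-s|\le L^{-5}.
\end{equation}
Let $\mathcal S=\{\xi\in H_M:\|\xi\|=1,\ \|\Pi_N\xi\|\ge1/2\}$.

\emph{Step 1: one adapted solution.} Fix deterministic $s\in[0,\tau/2]$ and $\xi\in\mathcal S$. Solve \eqref{adj} \emph{forward} from $p_s=\xi$, so that $p$ is adapted. We claim that
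\begin{equation}\label{one}
\PP\Big(\theta=\tau,\ \sup_{s\le t\le s+L^{-5}}|\Pi_Ep_t|<\delta\Big)\le2^{-\lfloor L^{15}\rfloor}.
\end{equation}

Let $F(z)=\nu\Delta z+\Pi_MB(z,z)$. On $H_M\times H_M$ consider the polynomial vector fields
\[
X_0(z,p)=(F(z),-DF(z)^*p),\qquad X_j=(e_j,0)\quad(1\le j\le d).
\]
For $\chi\in H_M$ let $\phi_\chi(z,p)=\la p,\chi\ra$. By It\^o's formula, for each $j$ the processes $g_I(t)=(X_I\phi_{e_j})(z_t,p_t)$ satisfy \eqref{chain} up to time $\theta$.

The vector fields are bounded by $CL^4$ on the complex $1$-neighbourhood of the set $\{\|z\|\le C_R,\ \|p\|\le2\}$. Suppose $I$ has $l\le3n+2$ letters. Apply Cauchy's estimate $l$ times, shrinking the neighbourhood by $1/l$ each time. On that set we obtain
\begin{equation}\label{upper}
|X_I\phi_{e_j}|\le3(CL^4l)^l\le L^{6(3n+2)}\le\Lambda^n .
\end{equation}
Next, $X_jX_0\phi_\chi=-\phi_{\Pi_M\tilde B(e_j,\chi)}$. Since $(C_0N+1)M_0\le M$, every $\phi_\chi$ with $\chi\in\cV_l$, $l\le C_0N$, equals $\pm X_I\phi_{e_j}$ for some $j$ and some word $I$ of weight $3l\le n$. So by Lemma \ref{brackets},
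\begin{equation}\label{lower}
\|\Pi_Np\|\ge\tfrac14\quad\Longrightarrow\quad\max_j\max_{|I|\le n}|X_I\phi_{e_j}(z,p)|\ge\tfrac14C_0^{-N}\ge\Lambda^{-n}.
\end{equation}

The interval $[s,s+L^{-5}]$ contains $\lfloor L^{15}\rfloor$ consecutive intervals $[s',s'+1/\Lambda]$. Fix one of them and work on the event $\{\theta>s'\}$. By \eqref{slow}, we have $\|p_t\|\le2$ and $\|\Pi_Np_t\|\ge1/4$ on this interval up to time $\theta$. Choose $j$, measurably with respect to $\cF_{s'}$, so that the bound \eqref{lower} holds at time $s'$.

We extend the corresponding $g_I$ beyond $\theta\wedge(s'+1/\Lambda)$ as follows. Those with $|I|\in\{3n+1,3n+2\}$ are set equal to zero, and the others are defined by \eqref{chain}, by downward induction on $|I|$. By \eqref{upper}, Lemma \ref{norris} applies to this chain, started at time $s'$. Hence
\[
\PP\Big(\theta\ge s'+1/\Lambda,\ \sup_{s'\le t\le s'+1/\Lambda}|\Pi_Ep_t|<\delta\ \Big|\ \cF_{s'}\Big)\le\frac12 .
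\]
Successive conditioning gives \eqref{one}.

\emph{Step 2: all solutions.} Since $\dim H_M\le CL^4$, the set $\mathcal S$ contains an $e^{-L}$-net with at most $\exp(CL^5)$ points. Let $\Omega_1$ be obtained from $\{\theta=\tau\}$ by removing the events in \eqref{one}, for all $\xi$ in the net and all $s$ in the grid $L^{-5}\Z\cap[0,\tau/2]$. By \eqref{one} and Lemma \ref{stop}, $\PP(\Omega_1)\ge1-C\tau$.

From now on we argue pathwise on $\Omega_1$. Let $s$ be a grid point and let $p$ be any solution with $p_s\in\mathcal S$. Compare it with the solution issued from the nearest point of the net. By \eqref{slow} and \eqref{delta}, we have $|\Pi_Ep_t|\ge\delta-2e^{-L}\ge\delta/2$ for some $t\in[s,s+L^{-5}]$. As $\|\dot p\|\le CL^4$ there, $|\Pi_Ep|\ge\delta/4$ on an interval of length $\delta L^{-5}$. By linearity, every nonzero solution satisfies, at every grid point $s$,
\begin{equation}\label{low}
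p_s/\|p_s\|\in\mathcal S\quad\Longrightarrow\quad\|p_s\|\le4\delta^{-3/2}L^{5/2}\|\Pi_Ep\|_{L^2(0,\tau)} .
\end{equation}

\emph{Step 3: dissipation.} If $\|p_0\|\le e^{-L}\|p_\tau\|$, then \eqref{obsineq} holds. Assume the contrary. By \eqref{B} and Young's inequality,
\[
\frac{\dd}{\dd t}\log\|p_t\|^2\ge\nu\frac{\|p_t\|_1^2}{\|p_t\|^2}-C .
\]
It follows that $\|p_0\|\le C\|p_s\|$ for all $s\le\tau$, and that $\nu\int_0^\tau\|p_t\|_1^2\|p_t\|^{-2}\dd t\le2L+C$. So there is $t\le\tau/2$ with $\|p_t\|_1^2\le CL^{7/6}\|p_t\|^2$. At this time,
\[
\|(1-\Pi_N)p_t\|^2\le N^{-2}\|p_t\|_1^2\le CL^{-1/30}\|p_t\|^2 .
\]
By \eqref{slow}, $p_s/\|p_s\|\in\mathcal S$ at the nearest grid point $s$. Now \eqref{low} and \eqref{delta} give \eqref{obsineq}.
\end{proof}

\section{Proof of Proposition \ref{TV}}\label{S4}

Fix $r\in(0,1]$ and $R\ge1$. For a Borel function $f:H\to[0,1]$ let
\[
\omega(f;\eps,R')=\sup\{|f(v)-f(\tilde v)|:v,\tilde v\in\cB_{r,R'},\ \|v-\tilde v\|\le\eps\}.
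\]

\subsection{One step of the coupling}

\begin{lemma}\label{step}
Let $\eps$ be small enough, $L=|\log\eps|$ and $\tau=L^{-1/6}$. Then for all $R'\le R$ and all Borel $f:H\to[0,1]$,
\[
\omega(P_\tau f;\eps,R')\le\omega\big(f;\eps^{201/200},R'+C\tau^{1/4}\big)+C\tau .
\]
\end{lemma}

\begin{proof}
Let $v$ and $\tilde v=v+\eps\xi$ belong to $\cB_{r,R'}$, with $\|\xi\|\le1$. We use the objects $w,\zeta,\theta,M,\Omega_1$ of Section \ref{S3}, associated with $v$. Put $K=\eps^{-1/100}$, so that $K\ge\exp(L^{19/20})$.

\emph{Step 1: a finite set of controls.} Consider the paths $h:[0,\tau]\to E$ with $h_0=0$ and $\|\dot h\|_{L^2}\le K$. They satisfy $|h_t-h_s|\le K|t-s|^{1/2}$. Classify them by their values on a time grid of mesh $cK^{-4}$, rounded to accuracy $c/K$, and pick one from each class. This gives a deterministic $1/K$-net $\cH$ for $\|\cdot\|_\infty$, with
\[
|\cH|\le\exp(K^5)=\exp(\eps^{-1/20}).
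\]
For $h\in\cH$ and a continuous path $x$ in $E$ with $x_0=0$, put
\[
\ell_h(x)=\|D\Phi^M_\tau(v,x)(\xi,h)\|\quad\text{if }\|x\|_\infty\le2,
\]
and $\ell_h(x)=0$ otherwise. By Lemma \ref{det}(i), $\ell_h$ is $CK$-Lipschitz on $\{\|x\|_\infty\le2\}$.

On $\Omega_1$, every solution of \eqref{adj} satisfies
\[
\la D\Phi^M_\tau(v,\zeta)(\xi,h),p_\tau\ra=\la\xi,p_0\ra+\int_0^\tau\la\dot h_t,p_t\ra\,\dd t .
\]
The convex set $\{D\Phi^M_\tau(v,\zeta)(\xi,h):\|\dot h\|_{L^2}\le K\}$ is therefore at distance at most $\eps$ from $0$. Otherwise, separation would give a unit vector $p_\tau$ with $\la\xi,p_0\ra-K\|\Pi_Ep\|_{L^2}>\eps$, contrary to \eqref{obsineq}. Hence
\begin{equation}\label{min}
\min_{h\in\cH}\ell_h(\zeta)\le C/K\quad\text{on }\Omega_1 .
\end{equation}

\emph{Step 2: realising a deterministic shift.} Fix $h\in\cH$ and put $\lambda=\eps^{-3/4}$. Define $(w^h,\zeta^h)$ by $w^h_0=\tilde v$, $\zeta^h_0=0$ and
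\begin{gather*}
\dd w^h=\big(\nu\Delta w^h+B(w^h,w^h)\big)\dd t+\dd\zeta^h,\qquad\dd\zeta^h=Q(w^h)\dd W+b_t\,\dd t,\\
b_t=\mathbf 1_{t<\theta_h}(\eps\dot h_t-\lambda y_t),\qquad y=\zeta^h-\zeta-\eps h,\qquad\theta_h=\theta\wedge\inf\{t:|y_t|\ge\eps^{5/4}\}.
\end{gather*}
Up to $\theta_h$ we have $w^h=\Phi(\tilde v,\zeta^h)$, so this is an equation for $\zeta^h$ with Lipschitz path-dependent coefficients. After $\theta_h$ it is \eqref{NS}. Thus it has a unique adapted solution. By Lemmas \ref{det}(i) and \ref{stop}, for $t\le\theta_h$,
\begin{equation}\label{close}
|\zeta^h_t-\zeta_t|\le2\eps K,\qquad\|w^h_t-w_t\|\le C\eps K,\qquad|Q(w_t^h)^{-1}|\le R'+C\tau^{1/4}.
\end{equation}

Up to $\theta_h$ we have
\[
\dd y=-\lambda y\,\dd t+(Q(w^h)-Q(w))\dd W,\qquad|Q(w^h)-Q(w)|\le\varsigma:=C\eps K .
\]
Let $\alpha=\lambda/(2\varsigma^2)$. The drift of $e^{\alpha|y|^2}$ is at most $\alpha e^{\alpha|y|^2}(\varsigma^2-\lambda|y|^2)$, and this is at most $\lambda$. Hence $\E\exp(\alpha|y_{\theta_h}|^2)\le1+\lambda$. Since $\alpha\eps^{5/2}=c\eps^{-23/100}$, we get
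\begin{equation}\label{tail1}
\PP(\theta_h<\theta)\le\exp(-\eps^{-1/5}).
\end{equation}

Let $u_t=Q(w^h_t)^{-1}b_t$ for $t<\theta_h$, and $u_t=0$ afterwards. Then $\int_0^\tau|u_t|^2\dd t\le C(\eps K+\eps^{1/2})^2\le C\eps$. Put
\[
\cE_h=\exp\Big(-\int_0^\tau\la u_t,\dd W_t\ra-\frac12\int_0^\tau|u_t|^2\dd t\Big).
\]
By Girsanov's theorem and uniqueness in law, the law of $(w^h,\zeta^h)$ on $[0,\tau]$ under $\cE_h\PP$ is that of the solution $\tilde w$ of \eqref{NS} issued from $\tilde v$, together with its forcing path $\tilde\zeta$. The exponential martingale inequality gives
\begin{equation}\label{tail2}
\PP(\log\cE_h<-\eps^{1/4})\le\exp(-c\eps^{-1/2}).
\end{equation}

Let $\Omega_2$ be the part of $\Omega_1$ on which $\theta_h=\tau$ and $\log\cE_h\ge-\eps^{1/4}$ for all $h\in\cH$. By \eqref{tail1}, \eqref{tail2} and the bound on $|\cH|$, we have $\PP(\Omega_2)\ge1-C\tau$.

\emph{Step 3: choosing the shift.} Define weights with sum $1$ by
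\[
\pi_h(x)=\frac{\exp(-\eps^{-1/2}\ell_h(x))}{\sum_{h'\in\cH}\exp(-\eps^{-1/2}\ell_{h'}(x))}.
\]
On $\Omega_2$, \eqref{close} gives $|\ell_{h'}(\zeta^h)-\ell_{h'}(\zeta)|\le C\eps K^2$ for all $h,h'\in\cH$. Hence
\begin{equation}\label{weights}
\pi_h(\zeta^h)\ge\exp(-C\eps^{1/2}K^2)\,\pi_h(\zeta)\ge\exp(-\eps^{1/4})\,\pi_h(\zeta).
\end{equation}
Call $h$ \emph{good} if $\ell_h(\zeta)\le\min_{h'}\ell_{h'}(\zeta)+1/K$. The weights $\pi_h(\zeta)$ of the other $h$ add up to at most $|\cH|\exp(-\eps^{-1/2}/K)\le\eps$.

Let $h$ be good and work on $\Omega_2$. By Lemma \ref{det}(iii), Taylor's formula for $\Phi^M_\tau$, and \eqref{min},
\[
\|w^h_\tau-w_\tau\|\le Ce^{-rL^2}+\eps\,\ell_h(\zeta)+C\eps^{5/4}+C\eps^2K^2\le C\eps/K\le\eps^{201/200}.
\]
Both $w_\tau$ and $w^h_\tau$ lie in $\cB_{r,R'+C\tau^{1/4}}$, by Lemma \ref{stop}, Lemma \ref{det}(iii) and \eqref{close}. So $f(w^h_\tau)\ge(f(w_\tau)-\bar\omega)_+$, where $\bar\omega=\omega(f;\eps^{201/200},R'+C\tau^{1/4})$. Using the identity in law from Step 2 for each $h$, and then \eqref{weights}, we obtain
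\begin{align*}
P_\tau f(\tilde v)&=\sum_{h\in\cH}\E\big[\pi_h(\tilde\zeta)f(\tilde w_\tau)\big]
=\sum_{h\in\cH}\E\big[\cE_h\,\pi_h(\zeta^h)f(w^h_\tau)\big]\\
&\ge e^{-2\eps^{1/4}}\,\E\Big[\mathbf 1_{\Omega_2}\sum_{h\text{ good}}\pi_h(\zeta)f(w^h_\tau)\Big]\\
&\ge e^{-2\eps^{1/4}}(1-\eps)\,\E\big[\mathbf 1_{\Omega_2}(f(w_\tau)-\bar\omega)_+\big]
\ \ge\ P_\tau f(v)-\bar\omega-C\tau .
\end{align*}
Exchanging $v$ and $\tilde v$ completes the proof.
\end{proof}

\subsection{Iteration and proof of Proposition \ref{TV}}
We use Lemma \ref{step} with $R+1$ in place of $R$. Put
\[
\eps^{(i)}=\eps^{(201/200)^i},\qquad\tau_i=|\log\eps^{(i)}|^{-1/6},\qquad t_i=\sum_{j\ge i}\tau_j,\qquad R_i=R+C\sum_{j<i}\tau_j^{1/4}.
\]
The $\tau_i$ decrease geometrically. Hence $t_0\le C|\log\eps|^{-1/6}$, and $R_i\le R+1$ for all $i$ if $\eps$ is small. Let $f:H\to[0,1]$ be Lipschitz. Since $P_{t_i}=P_{\tau_i}P_{t_{i+1}}$, induction gives
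\[
\omega(P_{t_0}f;\eps,R)\le\omega(P_{t_i}f;\eps^{(i)},R_i)+C\sum_{j<i}\tau_j .
\]
As $i\to\infty$, Lemma \ref{stop} shows that $P_{t_i}f\to f$ uniformly on $\cB_{r,R+1}$. So the first term on the right tends to $0$, and
\[
\omega(P_{t_0}f;\eps,R)\le C|\log\eps|^{-1/6}.
\]
This bound does not involve the Lipschitz constant of $f$. Lipschitz functions with values in $[0,1]$ determine the total variation distance, so the proposition holds at time $t_0$. It holds at later times because this distance is nonincreasing in $t$. \qed

\subsection{Proof of Theorem \ref{main}(iii)}\label{S43}
Let $Q(v)$ be invertible and $t>0$. Take $R\ge\max\{1,\,3|Q(v)^{-1}|,\,C(\|v\|+3)\}$, with $C$ from Lemma \ref{det}(ii). Given $\delta>0$, by continuity of paths there is $0<r\le\min\{t/2,T_{\|v\|+1}\}$ such that
\[
\PP\Big(\sup_{s\le r}|\zeta_s|\le1,\ |Q(w_r)^{-1}|\le R/2\Big)\ge1-\delta .
\]
Let $\tilde w$ be the solution issued from $\tilde v$ and driven by the same $W$. As $\tilde v\to v$, we have $(\tilde w,\tilde\zeta)\to(w,\zeta)$ in probability, uniformly on $[0,r]$. Fix a small $\eps>0$. By Lemma \ref{det}(ii), if $\tilde v$ is close enough to $v$, then with probability at least $1-2\delta$ both $w_r$ and $\tilde w_r$ lie in $\cB_{r,R}$ and $\|w_r-\tilde w_r\|\le\eps$. The Markov property and Proposition \ref{TV} give
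\[
\limsup_{\tilde v\to v}\|P_t(v,\cdot)-P_t(\tilde v,\cdot)\|_{\TV}\le2\delta+C(r,R)|\log\eps|^{-1/6}.
\]
Let $\eps\to0$, and then $\delta\to0$. \qed

\section{Proof of irreducibility}\label{S5}

As in \cite{EM01,DP24}, we let the solution decay while the forcing path stays small.

\begin{proposition}\label{irr}
Assume Condition \ref{C2}, and let $r=T_1$ be given by Lemma \ref{det}. For all $R\ge1$ and $\eps>0$ there are $T,p>0$ such that
\[
P_T\big(v,\{u:\|u\|_{(r)}\le\eps\}\big)\ge p\qquad\text{for }\|v\|\le R .
\]
\end{proposition}

\begin{proof}
Let $\delta>0$ be small and $\vartheta=\inf\{t:|\zeta_t|\ge\delta\}$. For $t\le\vartheta$, the function $y=w-\zeta$ satisfies
\[
\frac{\dd}{\dd t}\|y\|^2=-2\nu\|y\|_1^2+2\la\nu\Delta\zeta+B(y+\zeta,\zeta),y\ra\le-\nu\|y\|^2+C\delta^2 .
\]
Hence
\begin{equation}\label{decay}
\|w_t\|\le Re^{-\nu t/2}+C\delta\le R+1,\qquad t\le\vartheta .
\end{equation}
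By Lemma \ref{det}(ii) on $[T-r,T]$, we can choose $\delta$ and $T>1$ so that $\|w_T\|_{(r)}\le\eps$ on $\{\vartheta>T\}$. It remains to bound $\PP(\vartheta>T)$ from below, uniformly in $v$. By \eqref{decay}, $a_t=Q(w_t)Q(w_t)^*$ is bounded for $t\le\vartheta$.

In case (a), let $D$ be the open cube $\{\max_j|x_j|<\delta/\sqrt d\}$ in $E$, let $t_1=0$, and put
\[
\psi(x)=\prod_j\cos\big(\pi\sqrt d\,x_j/(2\delta)\big).
\]
Since $a_t$ is diagonal and bounded, there is a constant $\lambda$ such that
\begin{equation}\label{bar}
\tfrac12\operatorname{tr}\big(a_tD^2\psi(x)\big)\ge-\lambda\psi(x),\qquad x\in D,\quad t_1\le t\le\vartheta .
\end{equation}

In case (b), let $D=\{|x|<\delta\}$ and $\psi(x)=(\delta^2-|x|^2)^2$. By Doob's inequality there is $t_1\in(0,T_{R+1}]$, independent of $v$, with $\PP(\sup_{t\le t_1}|\zeta_t|\le\delta/2)\ge1/2$. For $t_1\le t\le\vartheta$, Lemma \ref{det}(ii) and \eqref{decay} bound $\|w_t\|_{(t_1)}$. So $w_t$ stays in a fixed compact set, on which $QQ^*\ge c>0$. With $u=\delta^2-|x|^2$ we get
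\[
\tfrac12\operatorname{tr}(a_tD^2\psi)=4\la a_tx,x\ra-2u\operatorname{tr}a_t\ge4c\delta^2-Cu\ge-\lambda u^2
\]
for large $\lambda$. Thus \eqref{bar} holds again.

In both cases let $\vartheta_D\le\vartheta$ be the exit time of $\zeta$ from $D$. The function $\psi$ vanishes on $\partial D$, so by \eqref{bar} the process $e^{\lambda t}\psi(\zeta_{t\wedge\vartheta_D})$, $t\ge t_1$, is a submartingale. Hence
\[
\psi(0)\,\PP(\vartheta_D>T)\ge\E\psi(\zeta_{T\wedge\vartheta_D})\ge e^{-\lambda T}\E\psi(\zeta_{t_1\wedge\vartheta_D})\ge\tfrac14e^{-\lambda T}\psi(0).\qedhere
\]
\end{proof}

For small $\eps$, the ball $\mathcal U=\{\|u\|_{(r)}\le\eps\}$ lies in $\cB_{r,R_0}$ with $R_0=1+2|Q(0)^{-1}|$, and has diameter at most $2\eps$ in $H$. By Propositions \ref{TV} and \ref{irr}, it has the two properties used in the proof of Theorem \ref{main}.

\appendix

\section{Harris' theorem}

The following statement is classical. We include the short proof of \cite{HM11b}, in the form we need.

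\begin{lemma}\label{harris}
Let $V:H\to[1,\infty)$ be measurable with $P_tV\le e^{-ct}V+C_V$ for all $t\geq0$. Suppose that there are $T,\beta>0$ such that $\|P_T(v,\cdot)-P_T(\tilde v,\cdot)\|_{\TV}\le1-\beta$ whenever $V(v)+V(\tilde v)\le8C_V$. Then there is a unique invariant probability measure $\mu_*$, and \eqref{mix} holds.
\end{lemma}

\begin{proof}
We may enlarge $T$ so that $e^{-cT}\le1/4$. Let $b=\beta/(2C_V)$, $|f|\le1+bV$ and $S=V(v)+V(\tilde v)$. Split $f$ into a part bounded by $1$ and a part bounded by $bV$. Then
\[
|P_Tf(v)-P_Tf(\tilde v)|\le2\|P_T(v,\cdot)-P_T(\tilde v,\cdot)\|_{\TV}+b(S/4+2C_V).
\]
This is at most $2+bS/2$ if $S\ge8C_V$, and at most $2-\beta+bS/4$ otherwise. In both cases it is at most $\alpha(2+bS)$ for a constant $\alpha<1$. It follows that $|P_Tf+c_f|\le\alpha(1+bV)$, where $c_f=\inf(\alpha(1+bV)-P_Tf)$.

So $P_T$ acts as a strict contraction on the probability measures integrating $V$, for the complete metric $\int(1+bV)\,\dd|\mu-\mu'|$. Its fixed point $\mu_*$ is invariant for every $P_t$, because the $P_t$ commute. Since $P_sV\le(1+C_V)V$, we obtain \eqref{mix} for all $t$. Finally, \eqref{mix} and dominated convergence show that every invariant probability measure equals $\mu_*$.
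\end{proof}

\section{Proof of Proposition \ref{sharp}}

(i) Suppose first that $\cZ_0$ does not generate $\Z^2$. Then there is $x_0\in\T^2\setminus\{0\}$ with $k\cdot x_0\in2\pi\Z$ for all $k\in\cZ_0$. Let $Sw=w-w(\cdot+x_0)$. This operator vanishes on $E$, so $y=Sw$ solves
\[
\partial_ty=\nu\Delta y+B(w,y)+B(y,w(\cdot+x_0)).
\]
If $\cZ_0$ generates $\Z^2$ but Condition \ref{C1} fails, then all its elements have the same length. By \eqref{triad}, $B(u,u)=0$ for $u\in E$. In this case let $S=1-\Pi_E$. Then $y=Sw$ solves
\[
\partial_ty=\nu\Delta y+S\big(B(w,y)+B(y,\Pi_Ew)\big).
\]
In both cases $\|\partial_ty-\nu\Delta y\|\le C\|w\|_1\|y\|_1$, where $\|w\|_1\in L^2_{\rm loc}$, and $y$ is smooth in space for $t>0$. By Gronwall's lemma, $y_0=0$ implies $y_t=0$. By backward uniqueness for this differential inequality \cite{BT73}, $y_t=0$ implies $y_0=0$. Hence $P_t(0,\ker S)=1$, while $P_t(v,\ker S)=0$ whenever $Sv\ne0$.

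(ii) Let $\cZ_0=\{\pm(1,0),\pm(0,1),\pm(1,1)\}$. Let $\mathsf J$ be a skew-symmetric isometry of the four-dimensional space $H_1\subset E$, and put
\[
x=\Pi_1w,\qquad Q(w)=(\mathrm{Id}_E+2\nu\,\mathsf Jx\otimes\mathsf Jx)^{1/2}.
\]
Then $Q$ is a smooth function of $x$, it is invertible, and $|Q(w)|^2=6+2\nu|x|^2$. Let
\[
U=2\|w\|_{-1}^2-\|w\|^2,\qquad D=\sum_{|k|\ge2}(|k|^2-2)\la w,e_k\ra^2,
\]
so that $|x|^2\le U+D/4$. The nonlinearity conserves both $\|w\|$ and $\|w\|_{-1}$, and $Q(w)x=x$. So It\^o's formula gives
\[
\dd U=(4+2\nu D)\dd t+2\la x,\dd W\ra .
\]
Let $\psi$ be a primitive of $(\nu^{-2}+u^2)^{-3/4}$. It is bounded, and $|\psi''(u)|\le\psi'(u)\min\{3/(2|u|),\,3\nu/4\}$. The drift of $\psi(U)$ is therefore
\[
\psi'(U)(4+2\nu D)+2\psi''(U)|x|^2\ge\psi'(U)\big(4+2\nu D-3-\tfrac38\nu D\big)\ge\psi'(U)>0 .
\]
By localisation, $P_1(\psi\circ U)>\psi\circ U$ everywhere on $H$. Since $\psi\circ U$ is bounded, no invariant probability measure exists. \qed

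\end{document}
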